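\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\sph}{\widehat{\mathbb{C}}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\begin{abstract}
In 2005, Dritschel and McCullough showed that rational dilation fails on smoothly bounded plane domains with exactly two holes. We prove that it fails on every compact plane set whose interior has a component with two or more holes. No regularity is assumed, there may be infinitely many holes, and the counterexample is a diagonalizable matrix. Together with theorems of Sz.-Nagy and Agler, the method determines the bounded domains on which a contractive $H^\infty$ functional calculus for a matrix must be completely contractive. We also construct a contractive representation of an algebra of rational functions that is not completely bounded.
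\end{abstract}
\title[Spectral sets and the failure of rational dilation]{Spectral sets and the failure of rational dilation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $K\subset\C$ be compact and let $\Rat(K)$ be the algebra of rational functions with poles off $K$. We call $K$ a \emph{spectral set} for an operator $T$ on a Hilbert space $H$ if $\sigma(T)\subseteq K$ and $\|\phi(T)\|\leq\|\phi\|_K$ for all $\phi\in\Rat(K)$. Such an operator has a \emph{normal boundary dilation} if there is a normal operator $N$ on a larger space, with spectrum in $\partial K$, such that $\phi(T)=P_H\phi(N)|_H$ for all $\phi\in\Rat(K)$. Arveson (\cite{Arv69,Arv72}) proved that this happens exactly when
\begin{align}\label{cc}
\|F(T)\|\leq\|F\|_K
\end{align}
for every $n$ and every $F\in M_n(\Rat(K))$. One says that \emph{rational dilation holds} on $K$ if every operator with spectral set $K$ has a normal boundary dilation.

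Rational dilation holds on the disc by a theorem of Sz.-Nagy (\cite{SN53}), and on the annulus by a theorem of Agler (\cite{Agl85}). Agler, Harland and Raphael (\cite{AHR08}) found by machine computation a domain with two holes on which it fails. Dritschel and McCullough (\cite{DM05}) proved that it fails on all smoothly bounded domains with two holes, and Pickering (\cite{Pic10}) extended their argument to finitely many holes when the Schottky double is hyperelliptic. These proofs rely on function theory on the double. To our knowledge, the problem has remained open for a general domain with three or more holes.

We settle that problem, and allow arbitrary boundaries and infinite connectivity. A \emph{hole} of a bounded domain is a bounded component of its complement. Theorem~\ref{mainresult} says that if some component of the interior of $K$ has at least two holes, then there are a diagonalizable matrix $T$ with spectral set $K$ and a function $F\in M_2(\Rat(K))$ such that
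\begin{align*}
\|F(T)\|>\|F\|_K.
\end{align*}
In particular, rational dilation holds on the closure of a domain bounded by finitely many disjoint Jordan curves if and only if there are at most two curves.

The proof compares two facts about holomorphic functions with positive real part. Let $h_1$ and $h_2$ be Cayley transforms of two inequivalent Carath\'eodory extremal functions. We show in Theorem~\ref{obstruction} that if \eqref{cc} always holds for $n=2$, then any $g$ whose real part is dominated by those of $h_1$ and $h_2$ lies in the real span of
\begin{align*}
i,\quad h_1,\quad h_2,\quad ih_1h_2.
\end{align*}
On the other hand, there is such a $g$ that behaves like $h_2$ near one piece of the boundary and like $h_1$ near the rest. When the boundary has three pieces, these functions do not fit in that span. The estimates are independent of the number of boundary curves, so they survive approximation of an arbitrary set by smooth ones.

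Section~\ref{four} contains three further results. Theorem~\ref{hinfty} gives a complete answer to the corresponding problem for matrices and $H^\infty(\Omega)$, where $\Omega$ is any bounded domain without removable boundary points. Corollary~\ref{bdry} uses Kleski's theorem that matrix norms are attained at boundary representations (\cite{Kle14}) to produce counterexamples that are irreducible and admit only trivial dilations. Theorem~\ref{notcb} shows that for some compact sets, \eqref{cc} fails even if a constant is allowed on the right.

\section{Extremal functions}\label{two}
A \emph{regular domain} is a bounded domain whose boundary consists of finitely many disjoint analytic Jordan curves. A function is holomorphic (or meromorphic) on a compact set if it is so on a neighborhood of that set. We write $\D$ for the open unit disc, $\T$ for the unit circle and $\sph$ for the Riemann sphere.

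The following setting covers approximation from outside and from inside. Fix a domain $U$, a regular domain $V$ with $\ol V\subset U$, and a uniformly bounded sequence of regular domains $\Omega_j\supseteq U$ such that
\begin{align*}
\ol{\Omega}_{j+1}\subset\Omega_j\ \text{ for all }j,\qquad\text{or}\qquad \ol{\Omega}_{j}\subset\Omega_{j+1}\ \text{ for all }j.
\end{align*}
Limits of functions are taken locally uniformly on $U$. Let $\B_n$ be the set of limits of sequences of holomorphic maps $F_j:\Omega_j\to M_n$ with $\|F_j\|_{\Omega_j}\leq1$. Because the domains are nested, we may take $F_j$ holomorphic on $\ol\Omega_j$, and passing to a subsequence of $(\Omega_j)$ does not change $\B_n$. We pass to subsequences freely. The set $\B:=\B_1$ is compact, is closed under products and under composition with automorphisms of $\D$, and contains a nonzero multiple of $z$.

The components $D_1,\dots,D_m$ of $\sph\setminus V$ will be called \emph{ends}. We orient $\Gamma_e:=\partial D_e$ as part of $\partial V$. The end $D_e$ is \emph{essential} if some function in $\B$ has no holomorphic continuation from $\Gamma_e$ to $D_e$. Our aim is to find a diagonalizable matrix $T$ with eigenvalues in $U$ such that
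\begin{align}\label{goal}
\|\phi(T)\|\leq 1\ \text{ for all }\phi\in\B,\qquad \|F(T)\|>1\ \text{ for some }F\in\B_2.
\end{align}

The matrix will come from a separation argument that goes back to Agler and is used in \cite{DM05} and \cite{DJM16}. Let $S\subset\C$ be finite and let $\Phi$ be a compact set of functions $S\to\D$ that contains $0$. Let $\mathcal C_n(\Phi)$ be the cone of all finite sums of kernels
\begin{align}\label{gen}
x(z)\bigl(1-\phi(z)\ol{\phi(w)}\bigr)x(w)^{\ast},\qquad z,w\in S,
\end{align}
where $\phi\in\Phi$ and $x:S\to\C^n$.

\begin{lemma}\label{cone}
Let $F:S\to M_n$ and $M>0$. If $M^21_n-F(z)F(w)^{\ast}$ is not in $\mathcal C_n(\Phi)$, then there is a diagonalizable matrix $T$ with spectrum $S$ such that $\|\phi(T)\|\leq1$ for all $\phi\in\Phi$ and $\|F^{t}(T)\|>M$, where $F^t$ is the transpose of $F$.
\end{lemma}
\begin{proof}
Choose $r<1$ with $|\phi|\leq r$ for all $\phi\in\Phi$. On the kernel \eqref{gen}, the functional $\tau(k)=\sum_z\operatorname{tr}k(z,z)$ is at least $(1-r^2)\sum_z\|x(z)\|^2$. So the cone has a compact base and is closed. Separate the given kernel from the cone and add a small multiple of $\tau$ to the separating functional. This gives a Hermitian linear functional $L$ that is negative on the given kernel and positive on \eqref{gen} whenever $x\neq0$.

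Give the functions $S\to\C^n$ the inner product $\ip xy=L(x(z)y(w)^{\ast})$, and let $T$ be multiplication by $z$. Positivity of $L$ on \eqref{gen} says that $\|\phi(T)\|\leq1$. If $e_1,\dots,e_n$ are the constant functions given by the standard basis, negativity of $L$ on the given kernel says that
$\sum_l\|\sum_kF_{kl}(T)e_k\|^2>M^2\sum_k\|e_k\|^2$.
\end{proof}

We recall Ahlfors's solution of the two-point extremal problem (\cite{Ahl50}). Let $a\neq b$ be points of $V$. For each $j$ there are functions $f_j$ and $\psi_j$ with the following properties.
\begin{enumerate}[(i)]
\item $f_j$ is holomorphic on $\ol\Omega_j$ and maps each boundary curve bijectively onto $\T$. Also $f_j(a)=0$ and $c_j:=f_j(b)>0$.
\item With $q(z)=(z-a)(z-b)$, the function $q\psi_j$ is holomorphic on $\ol\Omega_j$, and $d\mu_j:=f_j\psi_j\,dz$ is a probability measure on $\partial\Omega_j$.
\end{enumerate}
By the residue theorem, if $\phi$ is holomorphic on $\ol\Omega_j$ and $\phi(a)=0$, then
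\begin{align}\label{dual}
\int\phi\ol{f_j}\,d\mu_j=\int_{\partial\Omega_j}\phi\psi_j\,dz=\phi(b)/c_j.
\end{align}
Taking $\phi=z-a$ shows that $c_j$ is bounded away from $0$. For any $\phi$ holomorphic on $\ol\Omega_j$, Cauchy's formula gives
\begin{align}\label{cauchy}
|(\phi q\psi_j)(z)|\leq\frac{C}{\operatorname{dist}(z,\partial U)}\int|\phi|\,d\mu_j,\qquad z\in U,
\end{align}
with $C$ independent of $j$. Thus $(q\psi_j)$ is a normal family on $U$. Its values at $b$ are $(b-a)/(2\pi ic_j)$, which stay away from $0$. Along a subsequence we therefore have $f_j\to f$ and $q\psi_j\to q\psi$, where $\psi\not\equiv0$. Put $c=f(b)$, so that $0<c<1$.

\begin{lemma}\label{exposed}
For each $z\in U$ there is a constant $C_z$ such that
\begin{align*}
|\phi(z)-f(z)|^2\leq C_z\,(c-\re\phi(b))
\end{align*}
for all $\phi\in\B$ with $\phi(a)=0$. Moreover $|\phi(b)|\leq c$ for all such $\phi$.
\end{lemma}
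\begin{proof}
Write $\phi=\lim\phi_j$, where $\phi_j$ is holomorphic and bounded by $1$ on $\ol\Omega_j$. After composing with automorphisms of $\D$, we may assume $\phi_j(a)=0$. By \eqref{dual}, $|\phi_j(b)|\leq c_j$ and
\begin{align*}
\int|\phi_j-f_j|^2\,d\mu_j\leq 2-2\re\phi_j(b)/c_j.
\end{align*}
Apply \eqref{cauchy} to $\phi_j-f_j$ and let $j\to\infty$. This proves the estimate uniformly on compact sets on which $q\psi$ has no zeros. The zeros are isolated, so the maximum principle covers them too.
\end{proof}

So $f$ is the unique function that maximizes $\re\phi(b)$ among the $\phi\in\B$ vanishing at $a$. We denote it by $f_{a,b}$. The next lemma says that the kernel $1-f(z)\ol{f(w)}$ is extreme in the scalar cone, in a stable way. Its implied constants do not depend on $s$ or on the number of terms.

\begin{lemma}\label{stable}
Let $f=f_{a,b}$, let $S\subset U$ be a finite set containing $a$ and $b$, and let $0<s<1$. Suppose that $\phi_k\in\B$, $\phi_k(a)=0$, $x_k:S\to\C$, and
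\begin{align}\label{near}
\sum_kx_k(z)\bigl(1-\phi_k(z)\ol{\phi_k(w)}\bigr)\ol{x_k(w)}=1-f(z)\ol{f(w)}+O(s^2)
\end{align}
on $S\times S$. Put $t_k=x_k(a)$. Then for $z,w\in S$,
\begin{align*}
\sum_k|x_k(z)-t_k|^2=O(s^2),\qquad
\sum_k|t_k|^2\,\bigl|\phi_k(z)\ol{\phi_k(w)}-f(z)\ol{f(w)}\bigr|^2=O(s^2).
\end{align*}
\end{lemma}
\begin{proof}
Rotate each $\phi_k$ so that $\phi_k(b)\geq0$, and put $d_k=c-\phi_k(b)\in[0,c]$. There is an $r<1$, depending only on $S$ and $U$, with $|\phi_k|\leq r$ on $S$. Define vectors in $\ell^2$ by
\begin{align*}
t=(t_k),\qquad \xi(z)=(x_k(z)-t_k),\qquad \eta(z)=(x_k(z)\phi_k(z)-t_kf(z)).
\end{align*}
Setting $w=a$ in \eqref{near} gives $\|t\|^2=1+O(s^2)$ and $\ip{\xi(z)}{t}=O(s^2)$. Hence \eqref{near} can be rewritten as
\begin{align}\label{gram}
\ip{\xi(z)}{\xi(w)}=\ip{\eta(z)}{\eta(w)}+f(z)\ip{t}{\eta(w)}+\ol{f(w)}\ip{\eta(z)}{t}+O(s^2).
\end{align}
Since $\sum_k|x_k(b)|^2=1+\|\xi(b)\|^2+O(s^2)$, the case $z=w=b$ of \eqref{near} reads
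\begin{align*}
(1-c^2)\|\xi(b)\|^2+\sum_k|x_k(b)|^2\bigl(c^2-\phi_k(b)^2\bigr)=O(s^2).
\end{align*}
Both terms are nonnegative. So $\|\xi(b)\|=O(s)$, and then $\sum_k|t_k|^2d_k=O(s^2)$. Lemma~\ref{exposed} now gives $\sum_k|t_k|^2|\phi_k(z)-f(z)|^2=O(s^2)$, which implies the second assertion.

Because $\eta_k=\xi_k\phi_k+t_k(\phi_k-f)$, we also obtain
\begin{align*}
\|\eta(z)\|&\leq r\|\xi(z)\|+O(s),\\
\ip{\eta(b)}{t}&=c\ip{\xi(b)}{t}-\sum_k\xi_k(b)d_k\ol{t_k}-\sum_k|t_k|^2d_k=O(s^2).
\end{align*}
Equation~\eqref{gram} with $w=b$ then shows that $\ip{\eta(z)}{t}=O(s\|\xi(z)\|+s^2)$. With $w=z$ it shows that
\begin{align*}
\|\xi(z)\|^2\leq r^2\|\xi(z)\|^2+O(s\|\xi(z)\|+s^2).
\end{align*}
Therefore $\|\xi(z)\|=O(s)$.
\end{proof}

We will need two different extremal functions with a common zero.

\begin{lemma}\label{twoextremals}
If at least two ends are essential, then there are $a\in V$ and $b_1,b_2\in V\setminus\{a\}$ such that $f_{a,b_2}$ is not a unimodular multiple of $f_{a,b_1}$.
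\end{lemma}
\begin{proof}
Suppose not. By uniqueness, $f_{b,a}=(c-f_{a,b})/(1-cf_{a,b})$, where $c=f_{a,b}(b)$. Passing from $(a,b)$ to $(a',b')$ through $(a,a')$ and $(a',a)$, we see that every $f_{a,b}$ is obtained from a single $f\in\B$ by an automorphism of $\D$. Hence for $a,b\in V$ and nonconstant $\phi\in\B$, the hyperbolic distance from $\phi(a)$ to $\phi(b)$ is at most that from $f(a)$ to $f(b)$. Letting $b\to a$ gives
\begin{align}\label{metric}
\max_{\phi\in\B}|\phi'(a)|=\frac{|f'(a)|}{1-|f(a)|^2},\qquad a\in V.
\end{align}
In particular $f'$ has no zeros in $V$.

Let $k_j$ be the Szeg\H{o} kernel of $\Omega_j$. Garabedian (\cite{Gar49}) proved that $2\pi k_j(a,a)$ is the maximum of $|\phi'(a)|$ over the unit ball of $H^\infty(\Omega_j)$. So a subsequence of $(2\pi k_j)$ converges on $U\times U$ to a kernel $k$ whose diagonal on $V$ is \eqref{metric}. A sesquiholomorphic kernel is determined by its diagonal, so on a small disc in $V$,
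\begin{align*}
k(z,w)=\frac{f'(z)^{1/2}\,\ol{f'(w)^{1/2}}}{1-f(z)\ol{f(w)}}.
\end{align*}
Functions in the unit ball of $H^\infty(\Omega_j)$ are contractive multipliers for $k_j$. Hence $(1-\phi(z)\ol{\phi(w)})k(z,w)$ is a positive kernel for each $\phi\in\B$. By Pick's theorem, $\phi=\tilde\phi\circ f$ for some $\tilde\phi\in H^\infty(\D)$, first on the small disc and then on all of $U$.

In particular $z=\Psi\circ f$ for some $\Psi\in H^\infty(\D)$, so $f$ is injective on $U$. Only one of the curves $f(\Gamma_e)$ is the outer boundary of $f(V)$. Choose an essential end $D_e$ for which $f(\Gamma_e)$ is not that curve. Then $f(\Gamma_e)$ bounds a closed Jordan region $\Delta\subset\D$ disjoint from $f(V)$. As $\Psi$ is injective on $\partial\Delta$, it maps $\Delta$ conformally onto a region bounded by $\Gamma_e$. That region is $D_e$, because $f$ sends the points of $D_e$ near $\Gamma_e$ into $\Delta$. Thus $(\Psi|_\Delta)^{-1}$ continues $f$ to $D_e$, with values in $\D$. Every $\phi\in\B$ then continues to $D_e$, a contradiction.
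\end{proof}

Fix $a,b_1,b_2$ as in the conclusion of Lemma~\ref{twoextremals}. From here on, for $\nu=1,2$, write $f^\nu=f_{a,b_\nu}$ and let $f^\nu_j$ be the corresponding functions on $\Omega_j$. Given $\omega_1,\omega_2\in\T$, define
\begin{align}\label{cayley}
h_\nu=\frac{1-\omega_\nu f^\nu}{1+\omega_\nu f^\nu},\qquad
h_{\nu,j}=\frac{1-\omega_\nu f^\nu_j}{1+\omega_\nu f^\nu_j}.
\end{align}
These functions have positive real part and equal $1$ at $a$. They give the following obstruction to dilation.

\begin{theorem}\label{obstruction}
Let $g=\lim g_j$, where $g_j$ is holomorphic on $\Omega_j$ and
\begin{align}\label{dominated}
|\re g_j|\leq C\max(\re h_{1,j},\re h_{2,j})\quad\text{on }\Omega_j,
\end{align}
with $C$ independent of $j$. If $g$ is not in the real span of $i$, $h_1$, $h_2$ and $ih_1h_2$, then some diagonalizable matrix with eigenvalues in $U$ satisfies \eqref{goal}.
\end{theorem}
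\begin{proof}
Put $k_\nu(z,w)=1-f^\nu(z)\ol{f^\nu(w)}$. Choose a finite set $S\subset U$ containing $a,b_1,b_2$, large enough that $k_1\neq k_2$ on $S\times S$ and that $g|_S$ is not in the real span of the restrictions of the four functions. Let $\Phi=\{\phi|_S:\phi\in\B,\ \phi(a)=0\}$.

Suppose that no matrix as in the statement exists. Automorphisms of $\D$ carry contractions to contractions, so the first condition in \eqref{goal} need only be tested when $\phi(a)=0$. By Lemma~\ref{cone}, $1_2-F(z)F(w)^{\ast}$ then lies in $\mathcal C_2(\Phi)$ for every $F\in\B_2$.

For $0<s<1$, let
\begin{align*}
H=\begin{pmatrix}h_1+C^2s^2h_2&sg\\ sg&h_2+C^2s^2h_1\end{pmatrix},
\end{align*}
and define $H_j$ on $\Omega_j$ in the same way. The diagonal entries of $\re H_j$ are positive, and their product is at least $C^2s^2\bigl((\re h_{1,j})^2+(\re h_{2,j})^2\bigr)$. So $\re H_j\geq0$ by \eqref{dominated}, and $F=(H+1)^{-1}(H-1)$ belongs to $\B_2$. The identity
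\begin{align*}
2\bigl(H(z)+H(w)^{\ast}\bigr)=(H(z)+1)\bigl(1-F(z)F(w)^{\ast}\bigr)(H(w)+1)^{\ast}
\end{align*}
shows that $H(z)+H(w)^{\ast}$ lies in $\mathcal C_2(\Phi)$.

Let $E_\nu=(1+\omega_\nu f^\nu)/\sqrt2$, so that $E_\nu(z)(h_\nu(z)+\ol{h_\nu(w)})\ol{E_\nu(w)}=k_\nu(z,w)$. Conjugating by $\operatorname{diag}(E_1,E_2)$, we obtain $\phi_k\in\Phi$ and $x_k=(x_{k,1},x_{k,2})^t$, depending on $s$, such that
\begin{align}\label{decomp}
\sum_kx_k(z)\bigl(1-\phi_k(z)\ol{\phi_k(w)}\bigr)x_k(w)^{\ast}
=\begin{pmatrix}k_1(z,w)+O(s^2)&sG(z,w)\\ s\ol{G(w,z)}&k_2(z,w)+O(s^2)\end{pmatrix}.
\end{align}
Here $G(z,w)=E_1(z)(g(z)+\ol{g(w)})\ol{E_2(w)}$.

Put $t_{k,\nu}=x_{k,\nu}(a)$, and let $\delta_{k,\nu}$ be the maximum of $|1-\phi_k(z)\ol{\phi_k(w)}-k_\nu(z,w)|$ over $S\times S$. Lemma~\ref{stable} applies to each diagonal entry of \eqref{decomp} and gives
\begin{align}\label{small}
\sum_k|x_{k,\nu}(z)-t_{k,\nu}|^2=O(s^2),\qquad\sum_k|t_{k,\nu}|^2\delta_{k,\nu}^2=O(s^2).
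\end{align}
Since $k_1\neq k_2$, there is a $\kappa>0$, independent of $s$ and $k$, with $\delta_{k,1}+\delta_{k,2}\geq2\kappa$. Let $I=\{k:\delta_{k,2}\geq\kappa\}$. Then \eqref{small} implies
\begin{align*}
\sum_{k\in I}|x_{k,2}(w)|^2=O(s^2),\qquad\sum_{k\notin I}|x_{k,1}(z)|^2=O(s^2).
\end{align*}

Consider the upper right entry of \eqref{decomp}. For $k\in I$, replace $x_{k,1}(z)(1-\phi_k(z)\ol{\phi_k(w)})$ by $t_{k,1}k_1(z,w)$. For $k\notin I$, replace $(1-\phi_k(z)\ol{\phi_k(w)})\ol{x_{k,2}(w)}$ by $k_2(z,w)\ol{t_{k,2}}$. By \eqref{small} and the Cauchy--Schwarz inequality, the total error is $O(s^2)$. So $sG$ is within $O(s^2)$ of the linear space of kernels of the form $k_1(z,w)u(w)+v(z)k_2(z,w)$, where $u,v:S\to\C$. This space does not depend on $s$. Dividing by $s$ and letting $s\to0$, we find that it contains $G$. Equivalently, there are $u,v:S\to\C$ with
\begin{align}\label{relation}
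g(z)+\ol{g(w)}=\bigl(h_1(z)+\ol{h_1(w)}\bigr)u(w)+v(z)\bigl(h_2(z)+\ol{h_2(w)}\bigr).
\end{align}

It remains to solve \eqref{relation}. Subtracting the equations for $w=a$ and $w=b_2$ shows that $v=\alpha_2+\alpha_3h_1$ for some constants $\alpha_2,\alpha_3$. Then $h_1(z)\bigl(u(w)+\alpha_3\ol{h_2(w)}\bigr)$ is the sum of a function of $z$ and a function of $w$. As $h_1$ is not constant on $S$, the function $u+\alpha_3\ol{h_2}$ is a constant $\alpha_1$. Substituting and separating variables, we get a constant $\alpha_0$ such that, on $S$,
\begin{align*}
g=\alpha_0+\alpha_1h_1+\alpha_2h_2+\alpha_3h_1h_2,\qquad
\ol g=-\alpha_0+\alpha_1\ol{h_1}+\alpha_2\ol{h_2}-\alpha_3\ol{h_1h_2}.
\end{align*}
Averaging the first equation with the conjugate of the second gives
\begin{align*}
g=(\im\alpha_0)\,i+(\re\alpha_1)\,h_1+(\re\alpha_2)\,h_2+(\im\alpha_3)\,ih_1h_2
\end{align*}
on $S$. This contradicts the choice of $S$.
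\end{proof}

\section{Rational dilation}\label{three}
This section is devoted to the following theorem.

\begin{theorem}\label{mainresult}
Let $K\subset\C$ be compact, and suppose that a component $U$ of its interior has at least two holes. Then there are a diagonalizable matrix $T$ with eigenvalues in $U$ and a function $F\in M_2(\Rat(K))$ such that $K$ is a spectral set for $T$ and $\|F(T)\|>\|F\|_K$. In particular, rational dilation fails on $K$.
\end{theorem}

We stay in the setting of Section~\ref{two} and look for functions satisfying \eqref{dominated}. They come from a theorem of Bieberbach and Grunsky (see \cite{Gru78} or \cite{BK08}). Choose one point on each boundary curve of a regular domain $\Omega$, and let $a\in\Omega$. Then there is a meromorphic function $g$ on $\ol\Omega$ with simple poles at the chosen points and no other poles, such that $g(a)=1$, $\re g>0$ in $\Omega$, and $\re g=0$ on the rest of $\partial\Omega$. We call $g$ a \emph{Grunsky function}. The functions $h_{\nu,j}$ in \eqref{cayley} are of this kind.

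Grunsky functions are the extreme points of the set of normalized holomorphic functions with positive real part. They are central in \cite{AHR08} and \cite{DM05}, and their matrix analogues are studied in \cite{BG13}. What we need is a way to compare two of them that have the same poles in one end. Let $W_{e,j}$ be the intersection of $\Omega_j$ with the interior of $D_e$. It is a regular domain, bounded by $\Gamma_e$ and by the boundary curves of $\Omega_j$ that lie in $D_e$.

\begin{lemma}\label{comparison}
Let $g$ be meromorphic on $\ol W_{e,j}$. Suppose that its poles are simple and lie on $\partial\Omega_j$, that there is at most one on each curve, and that $\re g=0$ on the rest of $\partial\Omega_j\cap D_e$. If $\re g\geq0$ on $\Gamma_e$, then $\re g\geq0$ on $W_{e,j}$.
\end{lemma}
\begin{proof}
Let $p_k$ be the poles and let $n_k$ be the inward unit normal at $p_k$. Since $g$ is imaginary on the boundary near $p_k$, its principal part there is $m_kn_k/(z-p_k)$ with $m_k$ real. If every $m_k$ is positive, then $\liminf\re g\geq0$ at every boundary point of $W_{e,j}$, and the minimum principle finishes the proof.

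Suppose some $m_k$ is negative. Let $v$ be the harmonic function on $W_{e,j}$ that is $1$ on each curve carrying a pole with $m_k<0$, and $0$ on all other boundary curves, including $\Gamma_e$. The differential $-2i(\partial v/\partial z)\,dz$ is holomorphic on $\ol W_{e,j}$. Along the boundary it equals $\partial_nv\,|dz|$, where $\partial_n$ is the outward normal derivative. Multiply it by $g$, apply Cauchy's theorem with small indentations at the poles, and take real parts:
\begin{align*}
\int_{\Gamma_e}\re g\;\partial_nv\,|dz|+\pi\sum_km_k\,\partial_nv(p_k)=0.
\end{align*}
By Hopf's lemma, $\partial_nv>0$ where $v=1$ and $\partial_nv<0$ where $v=0$. Because no curve carries two poles, every term of the sum is negative. The integral is at most $0$, so we have a contradiction.
\end{proof}

Next we introduce functionals that are computed inside $U$ but detect the behavior of a function in one end. Let $f_j,\psi_j,\mu_j$ and their limits $f,\psi$ belong to a pair $(a,b)$, as in Section~\ref{two}, and let $\omega\in\T$. For $g$ holomorphic on $\Gamma_e$, put
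\begin{align*}
\ell_{e,j}(g)=\re\int_{\Gamma_e}g\,\ol\omega(1+\omega f_j)^2\psi_j\,dz,\qquad
\ell_{e}(g)=\re\int_{\Gamma_e}g\,\ol\omega(1+\omega f)^2\psi\,dz.
\end{align*}
These functionals are real-linear, and $\ell_{e,j}(g_j)\to\ell_e(g)$ whenever $g_j\to g$.

\begin{lemma}\label{functionals}
The functionals above have the following properties.
\begin{enumerate}[(i)]
\item $\ell_{e,j}$ vanishes at $i$ and at $(1-\omega f_j)/(1+\omega f_j)$.
\item If $g$ is meromorphic on $\ol W_{e,j}$, has poles only on $\partial\Omega_j$, and has $\re g\geq0$ on $W_{e,j}$, then $\ell_{e,j}(g)\geq0$.
\item If $D_e$ is essential, then $\ell_e(1)>0$ for all but at most one $\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
The points $a$ and $b$ are not in $D_e$. So for $\phi$ holomorphic on $\ol W_{e,j}$, Cauchy's theorem gives
\begin{align}\label{push}
\int_{\Gamma_e}\phi\psi_j\,dz=\int_{D_e}\phi\ol{f_j}\,d\mu_j,\qquad\text{and hence}\qquad
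\ell_{e,j}(\phi)=\int_{D_e}\re\phi\;|1+\omega f_j|^2\,d\mu_j.
\end{align}
Thus $\ell_{e,j}(i)=0$. For the other assertion in (i), use the first formula with $\phi=\ol\omega(1-\omega f_j)(1+\omega f_j)$. The integrand on the right is $\ol{\omega f_j}-\omega f_j$, which is imaginary.

For (ii), note that $g/(1+\epsilon g)$ is holomorphic on $\ol W_{e,j}$ and has nonnegative real part. Apply the second formula to it and let $\epsilon\downarrow0$.

For (iii), we have $\ell_e(1)\geq0$ by (ii). Suppose that it vanishes for two values $\omega\neq\omega'$. The function $|1+\omega\zeta|^2+|1+\omega'\zeta|^2$ has a positive minimum on $\T$, so $\mu_j(D_e)\to0$. The first formula in \eqref{push} then shows that
\begin{align*}
\int_{\Gamma_e}\frac{\phi(z)\psi(z)}{z-w}\,dz=0
\end{align*}
for all $\phi\in\B$ and all $w\in\C\setminus D_e$. Therefore $\phi\psi$ continues holomorphically from $\Gamma_e$ to $D_e$. This applies to $\phi=1$, and $\psi\not\equiv0$, so every $\phi\in\B$ continues meromorphically. The continuation has no poles, because $\phi^k\psi$ is holomorphic for every $k$. So $D_e$ is not essential.
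\end{proof}

\begin{theorem}\label{threeends}
If at least three ends are essential, then some diagonalizable matrix with eigenvalues in $U$ satisfies \eqref{goal}.
\end{theorem}
\begin{proof}
Let $D_1,D_2,D_3$ be essential, and choose $a,b_1,b_2$ by Lemma~\ref{twoextremals}. Form the functionals $\ell_e$ from the pair $(a,b_1)$, with $\omega=\omega_1$ chosen so that $\ell_e(1)>0$ for $e=1,2,3$. Define $h_\nu$ and $h_{\nu,j}$ by \eqref{cayley}. Lemma~\ref{functionals}(i) gives
\begin{align}\label{kernel}
\ell_e(i)=\ell_e(h_1)=0.
\end{align}
As a function of $\omega_2\in\T$, the number $\ell_e(h_2)$ is real-analytic and nonnegative, and its mean is $\ell_e(1)$. For $e=1,2,3$ it therefore has only finitely many zeros. Choose $\omega_2$ so that $\ell_e(h_2)>0$ for these three ends.

For $e=1,2,3$, let $g_{e,j}$ be a Grunsky function on $\Omega_j$ that has the poles of $h_{2,j}$ on the boundary curves in $D_e$, and the poles of $h_{1,j}$ on all other boundary curves. By Harnack's inequality there is a constant $C$ such that any two positive harmonic functions on $U$ that equal $1$ at $a$ have ratio at most $C$ on $\ol V$. This constant does not depend on $j$. Lemma~\ref{comparison} carries the resulting inequalities from $\partial V$ into the ends:
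\begin{align*}
C^{-1}\re h_{2,j}\leq\re g_{e,j}&\leq C\re h_{2,j}\quad\text{on }W_{e,j},\\
0\leq\re g_{e,j}&\leq C\re h_{1,j}\quad\text{on }W_{e',j}\text{ for every }e'\neq e.
\end{align*}
The second line also holds on $\ol V$. So $g_{e,j}$ satisfies \eqref{dominated}. Passing to a subsequence, we may assume that $g_{e,j}\to g_e$ for $e=1,2,3$. Lemma~\ref{functionals}(ii) and \eqref{kernel} give
\begin{align*}
\ell_e(g_e)\geq C^{-1}\ell_e(h_2)>0,\qquad 0\leq\ell_{e'}(g_e)\leq C\ell_{e'}(h_1)=0\quad(e'\neq e).
\end{align*}

Thus the real-linear map $(\ell_1,\ell_2,\ell_3)$ sends $g_1,g_2,g_3$ to a basis of $\mathbb R^3$. By \eqref{kernel}, its rank on the real span of $i,h_1,h_2,ih_1h_2$ is at most $2$. Some $g_e$ therefore lies outside this span, and Theorem~\ref{obstruction} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainresult}]
Choose open neighborhoods $O_j$ of $K$, each a finite union of regular domains with disjoint closures, such that $\ol O_{j+1}\subset O_j$ and $\bigcap_jO_j=K$. Let $\Omega_j$ be the component of $O_j$ that contains $U$. For $\phi\in\Rat(K)$ we have $\|\phi\|_{O_j}\to\|\phi\|_K$, so $\B$ contains the restriction to $U$ of the unit ball of $\Rat(K)$.

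The set $\sph\setminus U$ has at least three components. Taking $V$ far enough along an exhaustion of $U$ by regular domains, we may arrange that at least three ends meet $\sph\setminus U$. The interior of such an end contains a point of $\partial U\subseteq\partial K$, and hence a point $p\in\C\setminus K$. A nonzero multiple of $1/(z-p)$ lies in $\B$, so the end is essential.

Theorem~\ref{threeends} now gives a diagonalizable matrix $T$ with eigenvalues in $U$ and spectral set $K$, and some $F\in\B_2$ with $\|F(T)\|>1$. Write $F=\lim F_j$ with $\|F_j\|_{\Omega_j}\leq1$. Then $\|F_j(T)\|>1$ for large $j$. Extend such an $F_j$ by $0$ to the other components of $O_j$, and approximate it uniformly on $K$ by rational functions using Runge's theorem.
\end{proof}

\begin{remark}
Let $K$ be the closure of a domain bounded by finitely many disjoint Jordan curves. If there are one or two curves, then the theorems of Carath\'eodory and Mergelyan identify the uniform closure of $\Rat(K)$ with the disc algebra or an annulus algebra. Rational dilation then holds by \cite{SN53} and \cite{Agl85}. In every other case it fails by Theorem~\ref{mainresult}. The proof of Theorem~\ref{threeends} shows why the annulus escapes: two ends give a map of rank $2$, and $h_2$ and $ih_1h_2$ leave just enough room for that.
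\end{remark}

\begin{remark}
We do not claim a converse to Theorem~\ref{mainresult} for arbitrary compact sets. The theorem says nothing when every component of the interior has at most one hole, as happens for a Swiss cheese with empty interior. We leave the classification of such sets open.
\end{remark}

\section{Applications to representations of function algebras}\label{four}
For bounded analytic functions the classification is complete. A boundary point of a domain $\Omega$ is \emph{removable} if it has a neighborhood $N$ such that every function in $H^\infty(\Omega)$ extends holomorphically to $\Omega\cup N$. The algebra $H^\infty(\Omega)$ does not detect such points, so it is natural to exclude them.

\begin{theorem}\label{hinfty}
Let $\Omega\subset\C$ be a bounded domain without removable boundary points. The following are equivalent.
\begin{enumerate}[(i)]
\item $\Omega$ has at most one hole.
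\item For every matrix $T$ with eigenvalues in $\Omega$, if the map $\phi\mapsto\phi(T)$ is contractive on $H^\infty(\Omega)$, then it is completely contractive.
\item For every such matrix, if this map is contractive, then it is $2$-contractive.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (i). The hole, if there is one, is not a point. So $\Omega$ is conformally equivalent to the disc or to a nondegenerate annulus, and we may assume that it is one of these. By \cite{SN53} or \cite{Agl85}, inequality \eqref{cc} holds with $K=\ol\Omega$. Fej\'er means extend it to $M_n(H^\infty(\Omega))$. This proves (ii), and (ii) clearly implies (iii).

Suppose that $\Omega$ has at least two holes. Choose a regular domain $V$ with $\ol V\subset\Omega$ such that at least three ends meet $\sph\setminus\Omega$. Let $(\Omega_j)$ be an exhaustion of $\Omega$ by regular domains with $\ol V\subset\Omega_1$, and take $U=\Omega_1$. Then $\B_n$ is the restriction to $U$ of the unit ball of $M_n(H^\infty(\Omega))$.

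An end $D_e$ that meets $\sph\setminus\Omega$ has a point of $\partial\Omega$ in its interior. A continuation of $\phi\in H^\infty(\Omega)$ from $\Gamma_e$ to $D_e$ agrees with $\phi$ on the connected set $\Omega\cap D_e$. If $D_e$ were not essential, that boundary point would therefore be removable. So three ends are essential, and (iii) fails by Theorem~\ref{threeends}.
\end{proof}

We turn to boundary representations. With the supremum norms on $M_n(\Rat(K))$, every boundary representation is a point evaluation. The scalar norm is also compatible with the larger matrix norms
\begin{align*}
\|F\|_{\max}=\sup\{\|F(T)\|:K\text{ is a spectral set for }T\}.
\end{align*}
These make $\Rat(K)$ a separable unital operator algebra, which we denote by $\mathcal A_K$. Under the hypothesis of Theorem~\ref{mainresult}, its Choquet boundary is not commutative.

\begin{cor}\label{bdry}
Let $K$ be as in Theorem~\ref{mainresult}. There are $F\in M_2(\Rat(K))$ and an irreducible operator $T$ with spectral set $K$ such that
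\begin{align*}
\|F(T)\|=\|F\|_{\max}>\|F\|_K
\end{align*}
and $\phi\mapsto\phi(T)$ extends to a boundary representation for $\mathcal A_K$. Consequently, $T$ is a direct summand of each of its rational dilations that has $K$ as a spectral set.
\end{cor}
\begin{proof}
Take $F$ from Theorem~\ref{mainresult}. Kleski proved that every matrix over a separable operator system attains its norm at a boundary representation (\cite[Theorem 3.1 and Remark 3.4]{Kle14}). Apply this to $F$ and the operator system $\mathcal A_K+\mathcal A_K^{\ast}$ to obtain $\pi$, and put $T=\pi(z)$. Since $\pi$ is a contractive unital homomorphism on $\Rat(K)$, the set $K$ is spectral for $T$. The operator $T$ is irreducible because it generates the range of $\pi$ as a unital $C^{\ast}$-algebra.

A rational dilation of $T$ with spectral set $K$ gives a completely contractive dilation of $\pi|_{\mathcal A_K}$. The restriction of a boundary representation is maximal (see \cite[Section 3]{Kle14}), so this dilation splits.
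\end{proof}

Douglas and Paulsen (\cite{DP86}) showed that on the closure of a regular domain, \eqref{cc} holds up to a constant. Equivalently, an operator with such a spectral set is similar to one with a normal boundary dilation. Our last result shows that the constant cannot be chosen independently of the domain. The use of anticommuting unitaries is borrowed from the comparison of minimal and maximal operator spaces in \cite{Pau92}.

\begin{theorem}\label{notcb}
Let $d\geq3$ and $0<M_0<\sqrt{d/2}$. There are a compact set $X$ bounded by $d$ disjoint circles, a matrix $T$ with spectral set $X$, and a matrix-valued rational function $F$ with $\|F(T)\|>M_0\|F\|_X$. Consequently, there is a compact set $K$ for which $\Rat(K)$ has a contractive unital representation that is not completely bounded.
\end{theorem}
\begin{proof}
Fix distinct points $p_1,\dots,p_d$, and let $X_\epsilon$ be $\sph$ with the open discs of radius $\epsilon$ about these points removed. A M\"obius transformation carries $X_\epsilon$ into $\C$, but we compute in the original coordinate. Let $C_1,\dots,C_d\in M_n$ be anticommuting self-adjoint unitaries, and let $\ol{C_k}$ be the entrywise conjugate of $C_k$. Then
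\begin{align}\label{clifford}
\Bigl\|\sum_kC_k\otimes\ol{C_k}\Bigr\|=d,\qquad\Bigl\|\sum_k\lambda_k\ol{C_k}\Bigr\|^2\leq2\sum_k|\lambda_k|^2\quad(\lambda_k\in\C).
\end{align}

Fix $0<\delta<1/2$, and put $z_k=p_k+\epsilon/\delta$ and $S=\{\infty,z_1,\dots,z_d\}$. The function $F(z)=\sum_k\epsilon(z-p_k)^{-1}C_k$ satisfies
\begin{align*}
\|F\|_{X_\epsilon}\leq1+O(\epsilon),\qquad F(\infty)=0,\qquad F(z_k)=\delta C_k+O(\epsilon).
\end{align*}
Let $\Phi$ be the closure of the set of restrictions to $S$ of rational functions $\phi$ with $\|\phi\|_{X_\epsilon}\leq1$ and $\phi(\infty)=0$. Cauchy's formula gives $|\phi(z_k)|\leq\rho$ for $\phi\in\Phi$, where $\rho=\delta/(1-\delta)+O(\epsilon)$.

Suppose that the first assertion is false, and fix $M$ with $M_0<M<\sqrt{d/2}$. By Lemma~\ref{cone}, for small $\epsilon$ we can write
\begin{align*}
M^21_n-F(z)F(w)^{\ast}=Y(z)\bigl(1-Z(z)Z(w)^{\ast}\bigr)Y(w)^{\ast},\qquad z,w\in S,
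\end{align*}
where $Z$ is a diagonal matrix with entries in $\Phi$. The block rows $(M1_n\ \ YZ)$ and $(F\ \ Y)$ have the same Gram kernel. So there is a constant contraction $R=(R_{kl})_{k,l=1}^2$ with $(M1_n\ \ YZ)R=(F\ \ Y)$. Evaluating at $\infty$ gives $R_{11}=0$, and eliminating $Y$ gives
\begin{align*}
F=MR_{12}(1-ZR_{22})^{-1}ZR_{21}.
\end{align*}
Thus $F(z_k)$ is within $M\rho^2/(1-\rho)$ of $MR_{12}Z(z_k)R_{21}$. Tensor with $\ol{C_k}$ and sum over $k$. Since $Z$ is diagonal, \eqref{clifford} yields
\begin{align*}
d\delta-O(\epsilon)\leq M\rho\sqrt{2d}+Md\rho^2/(1-\rho).
\end{align*}
Let $\epsilon\to0$, divide by $\delta$, and let $\delta\to0$. We get $M\geq\sqrt{d/2}$, a contradiction.

For the second assertion, choose $X_d,T_d,F_d$ as above with $M_0=\sqrt d/2$. After affine changes of variable, the sets $X_d$ lie in disjoint closed discs that avoid $0$ and converge to it. Let $K=\{0\}\cup\bigcup_dX_d$. Then $\phi\mapsto\bigoplus_d\phi(T_d)$ is a contractive unital representation of $\Rat(K)$. Extend $F_d$ by $0$ near $K\setminus X_d$ and apply Runge's theorem. This shows that the completely bounded norm of the representation is at least $\sqrt d/2$ for every $d$.
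\end{proof}

\end{document}
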